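\documentclass[a4paper,11pt]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\Gm}{\mathbb G_m}\newcommand{\gr}{\operatorname{gr}^W}
\newcommand{\tb}{\operatorname{tb}}\newcommand{\KR}{\operatorname{KR}}
\newcommand{\ev}{\operatorname{ev}}\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\sA}{\mathsf A}\newcommand{\sB}{\mathsf B}\newcommand{\sC}{\mathsf C}
\newcommand{\sM}{\mathsf M}\newcommand{\sP}{\mathsf P}\newcommand{\sX}{\mathsf X}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}\newcommand{\cN}{\mathcal N}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
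\newtheorem{example}[theorem]{Example}

\title{Lagrangian fillings in Khovanov--Rozansky homology,\\
with applications to augmentations and exotic disks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An orientable exact Lagrangian filling of a Legendrian knot has a symplectic invariant, its chart in the $\Z/2$-graded augmentation variety, and a smooth invariant, its class in $\mathfrak{gl}_N$ Khovanov--Rozansky homology. We compute the second from the first when the filling is decomposable and $N$ is large. Up to a scalar, the class is the preimage, under a Lefschetz isomorphism, of the fundamental class of the irreducible component containing the chart.

It follows that smoothly isotopic decomposable fillings define isomorphic sheaves for suitable local systems. In particular, decomposable Lagrangian disks with different augmentations are never smoothly isotopic. As an application we construct Legendrian knots bounding arbitrarily many Lagrangian disks which are topologically but not smoothly isotopic.
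\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The $\Z/2$-graded augmentation category of a Legendrian knot is built from contact geometry, yet its size is a matter of smooth topology. Gorsky and Haiden~\cite{GH}, following \cite{HR,NRSS}, showed that the Calabi--Yau count of its objects over $\mathbb F_q$ is a value of the ruling polynomial. Rutherford~\cite{Rut} had identified that polynomial with a coefficient of the HOMFLY-PT polynomial.

The most interesting objects of the category come from one dimension higher, from exact Lagrangian surfaces in $B^4$ which fill the knot. We show that smooth topology controls these objects too. For decomposable fillings we obtain:
\begin{itemize}
\item a geometric formula for the Khovanov--Rozansky class of the surface,
\item a symplectic consequence of the existence of a smooth isotopy,
\item a criterion for exoticness which only involves augmentations.
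\end{itemize}

\subsection{Two invariants of a filling}

Let $K\subset\R^3$ be a Legendrian knot and $\Sigma$ an orientable exact Lagrangian filling of $K$. We assume that $\Sigma$ is \emph{decomposable}, that is, built from Legendrian isotopies, minima and saddles~\cite{EHK}. No assumption is made on its Maslov class.

Each rank one local system on $\Sigma$ determines an object of the $\Z/2$-graded augmentation category, which we treat as a category of sheaves~\cite{STZ,NRSSZ}. The augmentations isomorphic to such objects form an irreducible open subset $U_\Sigma$ of the augmentation variety, the \emph{chart} of $\Sigma$. Two charts meet exactly when they lie in the same irreducible component.

The underlying smooth surface defines a class $[\Sigma]_N$ in the $\mathfrak{gl}_N$ homology $\KR_N(K)$ of~\cite{KR}. This class depends only on the smooth isotopy class of $\Sigma$ relative to $K$~\cite{ETW}.

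\begin{theorem}\label{thm:intro}
Let $\Sigma_1,\dots,\Sigma_k$ be orientable decomposable fillings of a Legendrian knot $K$. For all large $N$ the classes $[\Sigma_i]_N$ are nonzero and have the following properties.
\begin{enumerate}
\item If the charts $U_{\Sigma_i}$ are pairwise disjoint, then the classes are linearly independent.
\item If $U_{\Sigma_i}$ meets $U_{\Sigma_j}$, then $[\Sigma_i]_N$ and $[\Sigma_j]_N$ are proportional.
\end{enumerate}
\end{theorem}

This follows from the formula for $[\Sigma]_N$ in Theorem~\ref{thm:class}. Part (1) has a consequence in which link homology does not appear.

\begin{corollary}\label{cor:intro}
If two orientable decomposable fillings of $K$ are smoothly isotopic relative to $K$, then they carry rank one local systems which define isomorphic objects of the $\Z/2$-graded augmentation category. In particular, decomposable Lagrangian disks with non-isomorphic augmentations are not smoothly isotopic.
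\end{corollary}

Individual charts are not smooth invariants: Casals and Gao~\cite{CG} found infinite families of smoothly isotopic fillings which are distinguished by their sheaves. The corollary says that the closure of the chart is a smooth invariant.

Earlier results in the direction of Theorem~\ref{thm:intro} concern particular examples. Li and Tange~\cite{LT} distinguished some Lagrangian disks by classical topology. Sundberg and Swann~\cite{SS} and Hayden and Sundberg~\cite{HS} distinguished slice disks by explicit calculations in Khovanov homology.

\subsubsection{Application: exotic Lagrangian disks}

Augmentations do not need the fundamental group of the complement, so they survive operations which destroy it.

\begin{theorem}\label{thm:exotic}
Let $D_1,\dots,D_k$ be decomposable Lagrangian disks filling $K$, with pairwise non-isomorphic augmentations. Their untwisted positive Whitehead doubles are realized by Lagrangian disks filling a common Legendrian knot. Relative to the boundary, these disks are all topologically isotopic, and no two are smoothly isotopic. Examples exist for every $k$.
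\end{theorem}

Exotic pairs of holomorphic disks are due to Hayden~\cite{Hay}. The idea of producing exotic disks by Whitehead doubling is that of Guth, Hayden, Kang and Park~\cite{GHKP}, whose hypothesis is stated in terms of knot Floer homology.

\subsection{Method and scope}

The main tool is a comparison, at the level of cubes of resolutions, between the low degree part of the $\mathfrak{gl}_N$ complex of a front and a weight complex of its augmentation variety (Theorem~\ref{thm:compare}). For positive braids, comparisons of this kind with triply graded homology are found in~\cite{STZ,Trinh,GL,CGGS}, and we borrow the use of Bott--Samelson compactifications from these works. Our treatment of negative crossings is modelled on the skein induction of~\cite{Rut}.

We place all the given fillings on a single front, where each becomes a face of the cube. Geometrically the face is a stratum at infinity, and we show that it can only be approached through the chart. A Lefschetz theorem, proved by adapting Mellit's $2$-form~\cite{Mel}, then identifies the class.

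The theorem has two limitations. We prove nothing about non-decomposable fillings. Also, the bound on $N$ depends on the fillings, so we make no claim about Khovanov homology itself.

\subsection*{Conventions}

Coefficients are complex numbers, and varieties are reduced. Links are oriented, and the \emph{sign} of a strand in a front records its direction. Strands are numbered from the bottom. Tangles are composed like functors, so the rightmost letter of a word is the leftmost piece of the front. The symbols $q$ and $t$ denote upward shifts of quantum and homological degree.

\section{Augmentation varieties}\label{sec:aug}

Section~\ref{ss:flags} recalls the description of augmentations by flags. We prove the Lefschetz theorem in Section~\ref{ss:lef} and construct the weight complex in Section~\ref{ss:cube}.

\subsection{Flags and rulings}\label{ss:flags}

A crossing is \textbf{even} if its two strands have the same sign, and \textbf{odd} otherwise. Even crossings are positive and odd ones are negative. Let $L$ be a plat front: $n$ left cusps above one another, then crossings at positions $k_1,\dots,k_m$, then $n$ right cusps. Write $e$ for the number of even crossings and $w$ for the writhe, so that $\tb=w-n$.

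A \textbf{ruling} $f$ of a sequence of $2n$ signs is a matching of positions of opposite sign. Its pairs are \textbf{chords}, and the \textbf{type} of a chord is the sign of its lower end. Two chords are disjoint, nested or \textbf{interlaced}. We write $s_kf$ for the result of exchanging positions $k$ and $k+1$, and $f_0$ for the ruling $\{1,2\},\{3,4\},\dots$. We assume that $L$ has equally many left and right cusps of each type. This holds when the rotation number vanishes, hence for fillable knots.

Let $\ell(f)$ be the number of pairs of chords which are either nested and of the same type, or disjoint and of opposite types. Suppose that $k$ and $k+1$ are not paired. If their signs differ, then $\ell(s_kf)=\ell(f)$. If their signs agree, then the two chords are interlaced in exactly one of $f$ and $s_kf$, and $\ell$ is smaller by one there. Put $\ell_0=\ell(f_0)$.

Let $(E,\partial)$ be the $\Z/2$-graded complex with basis $e_1,\dots,e_{2n}$, with parities given by the signs at the left cusps, and with $\partial e_{2i}=e_{2i-1}$. Let $G_\partial$ be its automorphism group and $T\cong\Gm^n$ the diagonal torus of $G_\partial$. A \textbf{flag} is a complete flag of graded subcomplexes. We use the following facts from \cite{Bar} and \cite[Section 5.2]{GH}.
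\begin{itemize}
\item Every flag is $G_\partial$-conjugate to a coordinate flag, and the orbits are classified by rulings.
\item If positions $k,k+1$ have opposite signs, the graded flag obtained by exchanging them consists of subcomplexes if and only if they are not paired. Its ruling is then $s_kf$.
\item If they have the same sign, every line in $F_{k+1}/F_{k-1}$ gives a flag, with ruling $f$ or $s_kf$. Exactly one line makes the two chords interlaced.
\end{itemize}

Let $Y=Y(L)$ be the variety of sequences of flags $F^0,\dots,F^m$ with the signs of the front, where $F^0$ is standard, $F^j$ differs from $F^{j-1}$ exactly in step $k_j$, and $F^m$ has ruling $f_0$. This is the $\Z/2$-graded augmentation variety, with a base point on each right cusp \cite{HR,NRSSZ}.

The rulings of the $F^j$ form a normal ruling $\rho$ of $L$. An even crossing is a \emph{switch} of $\rho$ if the ruling does not change there, a \emph{return} if $\ell$ increases, and a \emph{departure} if $\ell$ decreases. With $s$ switches and $r$ returns we have $s+2r=e$, and the stratum of $\rho$ is $Y_\rho\cong\Gm^s\times\mathbb A^r$. Rulings are detected by semicontinuous ranks, so ordering the strata lexicographically gives a filtration of $Y$ by closed subsets.

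\subsection{A Lefschetz theorem}\label{ss:lef}

Let $G$ be the group of even automorphisms of $E$, and $G_+$ the stabilizer of the standard flag. A point of $Y$ is recorded by frames $\gamma_j=\beta_1\cdots\beta_j\in G$. Here $\beta_j=1$ at an odd crossing. At an even crossing, $\beta_j$ is $\beta(z_j)=\left(\begin{smallmatrix}z_j&1\\1&0\end{smallmatrix}\right)$ on the two relevant basis vectors. In the last frame, $\partial$ has nonzero entries $t_1,\dots,t_n$ at the right cusps.

Suppose that $L$ is a knot. The scalars act trivially on $Y$, and the weights of $t_1,\dots,t_{n-1}$ form a basis of the characters of $T'=T/\Gm$. Hence
\[
Y\cong T'\times V,\qquad V=\{t_1=\dots=t_{n-1}=1\}.
\]
Put $\delta=e-n+1$.

\begin{proposition}\label{prop:lef}
There is a class $\omega\in H^2(V)$ such that, for all $i\ge0$ and all $k$, cup product gives an isomorphism
\[
\omega^i:\gr_{\delta-2i}H^k_c(V)\longrightarrow\gr_{\delta+2i}H^{k+2i}_c(V).
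\]
\end{proposition}

\begin{proof}
For maps to $G$ put $(\phi_1|\phi_2)=\operatorname{str}(\phi_1^{-1}d\phi_1\wedge d\phi_2\,\phi_2^{-1})$. As in \cite{Mel}, extend this by the rule
\[
(\phi_1|\cdots|\phi_r)=(\phi_1|\cdots|\phi_i\phi_{i+1}|\cdots|\phi_r)+(\phi_i|\phi_{i+1}).
\]
The exterior derivative is $\sum\phi_i^*\eta-(\phi_1\cdots\phi_r)^*\eta$, where $\eta$ is a multiple of the Cartan $3$-form of the supertrace. A chain endomorphism of an acyclic complex has supertrace zero. So $(\phi_1|\phi_2)=0$ for maps to $G_\partial$, and $\eta$ vanishes on $G_\partial$. It also vanishes on $G_+$ and on curves.

Locally on $V$ write $\gamma_m=h\pi b$, with $h\in G_\partial$, $b\in G_+$ and $\pi$ a constant permutation. Define the closed form
\[
\omega=(\beta_1|\cdots|\beta_m)-(h|\pi|b).
\]
Up to sign, $t_a$ is the ratio of the diagonal entries of $b$ at the two ends of the $a$-th chord. Another factorization changes $\omega$ by a sum of terms $\pm\dlog c_a\wedge\dlog t_a$. We will see that $t_n=\pm1$ on $V$, so these terms vanish. Thus $\omega$ gives compatible closed forms on all smooth varieties mapping to $V$, and hence a class in $H^2(V)$.

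On a stratum, factor each $\gamma_j$ in the same way and define $\omega_j$ accordingly. At an even crossing write $b\beta(z)=\beta(z')b'$. The $2\times2$ block of $b'$ is diagonal, with the two diagonal entries $b_k,b_{k+1}$ of $b$ exchanged. Therefore $(b|\beta(z))=0=(\beta(z')|b')$. Next write $\pi\beta(z')=h'\pi'b''$ with $h'\in G_\partial$ and $b''\in G_+$ depending only on $z'$. There are three cases.
\begin{itemize}
\item At a departure, $z'=0$ and $b''=1$.
\item At a return, $z'$ is arbitrary and $b''$ is unipotent.
\item At a switch, $z'\ne0$ and $b''$ has diagonal block $(z',-1/z')$.
\end{itemize}
In the last two cases one splits off an elementary matrix on the left of $\beta(z')$. If the two chords have opposite types, it commutes with $\partial$. Otherwise it does so after multiplication by the corresponding elementary matrix on the partner strands, which lies in $G_+$.

Forms in one variable vanish, so $\omega_j-\omega_{j-1}=(b''|b')$. This is zero except at switches. At a switch put $y=z'b_{k+1}/b_k$. The entries $b_k,b_{k+1}$ get multiplied by $y,-1/y$, and the increment is
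\[
\pm\bigl(\dlog b_k\wedge\dlog y+\dlog b_{k+1}\wedge\dlog y^{-1}\bigr),
\]
with the sign of the two strands. Elsewhere the diagonal entries are carried along the paths of the ruling.

Consider the ribbon graph whose vertices are the disks of $\rho$ and whose edges are its switches. Its thickening is an oriented surface with boundary $L$. Fixing the $t_a$ says that the $\dlog y$ form a $1$-cycle on this graph. So $t_n=\pm1$, and $V\cap Y_\rho\cong\Gm^{j}\times\mathbb A^r$ with $j=s-n+1$ and $j+2r=\delta$. Summing the increments gives $\sum_v\sum_{a<a'}\varphi_a\wedge\varphi_{a'}$, where $\varphi_a$ runs in cyclic order over the values of the cycle on the half-edges at $v$. This is a nonzero multiple of the intersection form of the surface. It is nondegenerate, since the boundary is connected.

The assertion therefore holds on every stratum. It follows for $V$ from the five lemma and the exactness of $\gr$.
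\end{proof}

\subsection{The weight complex}\label{ss:cube}

Let $L$ again be any plat front as in Section~\ref{ss:flags}. Starting from $\tau_0=f_0$ at the right end, move the lower ends of the chords down one step at a time, until we reach the ruling $\tau=\{1,n+1\},\dots,\{n,2n\}$. This gives rulings $\tau_i=s_{l_i}\tau_{i-1}$ for $1\le i\le\mu=\binom n2$. Each step interlaces two disjoint chords, exactly $\ell_0$ of the steps are even, and $\ell(\tau)=0$. Having ruling $\tau$ is the closed condition $\partial F_{n+i}\subset F_i$ for $0\le i\le n$.

Extend the word of $L$ by crossings at $l_1,\dots,l_\mu$, and let $\cE$ be the set of its $e+\ell_0$ even crossings. For $I\subset\cE$, let $Y_I$ be the projective variety of sequences of flags along the extended word, starting at the standard flag and ending with ruling $\tau$. We require $F^j=F^{j-1}$ for $j\in I$, and allow any line at the other even crossings. Then $Y_I=\bigcap_{j\in I}Y_{\{j\}}$, and
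\[
Y\cong Y_\emptyset\smallsetminus\textstyle\bigcup_jY_{\{j\}}.
\]
Indeed, going backwards from $\tau$ forces the rulings $\tau_i$, and going forwards from $\tau_0$ they determine the flags.

Fixing the sequence of rulings paves $Y_I$ by towers of affine line bundles. Each cell contains one $T$-fixed point $p$. Its dimension $\dim p$ is the number of $j\in\cE\smallsetminus I$ after which the two chords are not interlaced.

Let $R=H^*_T(\mathrm{pt})=\C[x_1,\dots,x_n]$. Let $\cD$ be the polynomial ring with one variable for each segment of a strand. A fixed point $p$ is a sequence of coordinate flags, so it colors each segment by one of the $n$ left cusps. This defines a homomorphism $\chi_p:\cD\to R$.

\begin{lemma}\label{lem:gkm}
The ring $H^*_T(Y_I)$ is pure of Tate type, and is a free $R$-module with one generator of degree $2\dim p$ for each $p\in Y_I^T$. It equals $\cD/\bigcap_p\ker\chi_p$. Any two fixed points are joined by a chain in which consecutive characters $\chi_p$ are congruent modulo some $x_a-x_b$.
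\end{lemma}

\begin{proof}
The first claim follows from the paving. The variety is built by forming $\mathbb P^1$-bundles and passing to closed unions of cells, and restriction to such a union is surjective on cohomology. So the Chern classes of the lines $F^j_i/F^j_{i-1}$ generate. Freeness makes restriction to the fixed points injective, which gives the second claim.

Consider the indicator function of an equivalence class of fixed points. By the Chinese remainder theorem it lies in the localization of $H_T^*(Y_I)$ at every height one prime of $R$. By freeness it lies in $H_T^*(Y_I)$, whose degree zero part consists of constants.
\end{proof}

Write $H^k_{c,T}(Y)=H^k_c((Y\times\mathbb E)/T)$, where $\mathbb E$ is a product of $n$ punctured vector spaces of large dimension. The \textbf{weight complex} is $\cK^h=\bigoplus_{|I|=h}H_T^*(Y_I)$, with the alternating sum of restrictions as differential. The constant sheaves on the $Y_I$ resolve the extension by zero from $Y$. By purity the resulting spectral sequence gives
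\begin{equation}\label{eq:weight}
H^h(\cK)_{2i}\cong\gr_{2i}H^{2i+h}_{c,T}(Y).
\end{equation}

Let $S$ be a set of even crossings of $L$, and let $L_S$ be the front obtained by smoothing them. The subcomplex of $\cK$ indexed by the $I\supset S$ computes $Y(L_S)$ in the same way. This variety is a closed subset of
\[
Y^S=Y_\emptyset\smallsetminus\textstyle\bigcup_{j\notin S}Y_{\{j\}},
\]
locally cut out by $|S|$ equations. The inclusion of the subcomplex induces $\gr$ of a map
\[
\partial_S:H^k_{c,T}(Y(L_S))\to H^{k+|S|}_{c,T}(Y).
\]
This map comes from including the last term of the resolution on $Y^S$. The same resolution exists on any invariant open neighborhood $\cN$ of $Y(L_S)$ in $Y^S$. Therefore
\begin{equation}\label{eq:support}
\partial_S\text{ factors through }H^*_{c,T}(\cN\cap Y).
\end{equation}

\section{Legendrian tangles in Khovanov--Rozansky homology}\label{sec:tangles}

After recalling the foam formalism, we show that for large $N$ and in bounded degree, Legendrian tangles act on objects indexed by rulings just as they act on flags.

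\subsection{Reminder on foams}

Let $\Lambda=\C[u_1,\dots,u_N]^{S_N}$ with $\deg u_i=2$. We use the equivariant theory of \cite{RW,ETW}. Setting the elements of positive degree in $\Lambda$ to zero gives $\KR_N$.

\begin{enumerate}
\item[(F1)] Tangle diagrams give complexes of webs, compatibly with gluing. A positive crossing is $[\sB\to q^{-1}1]$ and a negative crossing is $[q1\to\sB]$. Here $1$ is the oriented smoothing and $\sB$ is the thick edge, in homological degree $0$. The complexes are invariant under planar isotopy and the second and third Reidemeister moves. A positive kink contributes $tq^{-N}$ and a negative kink $t^{-1}q^N$. Dots on thin edges act in degree $2$, and dots on the same component of a tangle are homotopic.

\item[(F2)] The state space of a closed web is a free graded $\Lambda$-module whose rank is the state sum of~\cite{MOY}. For a circle it is $q^{1-N}\Lambda[x]/\prod_i(x-u_i)$. It has a nondegenerate $\Lambda$-valued pairing of degree $0$ for which dots are self-adjoint. Over $\C(u_1,\dots,u_N)$ it splits into lines indexed by the colorings of the thin edges by $1,\dots,N$, where the same two distinct colors enter and leave each thick edge. A dot on an edge of color $i$ acts by $u_i$. The two maps between $\sB$ and $1$ are isomorphisms on the lines of colorings common to both webs. See also~\cite{RoW}.

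\item[(F3)] An oriented surface $\Sigma\subset B^4$ without closed components defines a class of bidegree $(0,(1-N)\chi(\Sigma))$ in the framing-corrected homology of its boundary. It is invariant under smooth isotopy relative to the boundary~\cite{ETW}. It is nonzero in the equivariant theory, since it is nonzero in the generic deformation~\cite{Wu09,ETW}. The half-twisted band which creates a positive crossing acts by the inclusion of the subcomplex $tq^{-1}1$, up to a nonzero scalar.
\end{enumerate}
The last statement is seen by writing the band as a positive kink followed by a saddle.

\subsection{The stable range}

We write $\sC_k$ for a left cusp, $\sP_k$ for an even crossing, $\sX_k$ for an odd crossing and $\sB_k$ for a thick edge between strands of equal sign. We write $\sA_k$ for $q^{N-1}$ times a right cusp. The negative crossing $\sM_k$ is $\sX_k$ or $\sP_k^{-1}$, according to the signs. There are exact triangles
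\begin{equation}\label{eq:tri}
\sP\to\sB\to q^{-1}1,\qquad q1\to\sB\to\sP^{-1}.
\end{equation}
In particular there is a map $\sP\to\sP^{-1}$ whose cone is an extension of two shifts of $1$.

A closed front $L$ with $n$ right cusps gives a complex $\langle L\rangle$. It is $t^wq^{-n-N\tb(L)}$ times the framing-corrected complex of the link. A statement holds \textbf{in the stable range} if, for each $j$, it holds in $q$-degrees at most $j$ once $N$ is large enough.

\begin{lemma}[cf.\ \cite{Wu08}]\label{lem:bound}
The $q$-degrees in the homology of $\langle L\rangle$ are bounded below independently of $N$.
\end{lemma}

\begin{proof}
The map $(x,y,z)\mapsto(x,-y,-z)$ changes the sign of the rotation number. So we may assume that the positive transverse push-off has self-linking number at least $\tb$. By \cite{Ben} it is the closure of a braid with $b$ strands and writhe $w'$, where $w'-b\ge\tb$. By the state sum, every web in the cube of this braid lives in degrees at least $-bN-\mathrm{const}$. The framing correction is $(t^{-1}q^N)^{w'}$.
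\end{proof}

From now on an \emph{object} is a sequence, indexed by $N$, of complexes of webs in the left half-plane. An object $Z$ is \textbf{negligible} if the homology of $\Theta Z$ vanishes in the stable range for every Legendrian tangle $\Theta$ which closes it up. Negligible objects form a thick subcategory, preserved by $\sC,\sA,\sP,\sX$. By \eqref{eq:tri} it is also preserved by $\sB$ and $\sP^{-1}$. We write $Z\approx Z'$ if the two objects are joined by a zigzag of maps with negligible cones.

All our objects are obtained from the empty tangle by these six operations. For such $Z$, Lemma~\ref{lem:bound} and \eqref{eq:tri} show that $q^NZ\approx0$.

\begin{lemma}\label{lem:rel}
The following relations hold, as do their reflections in a horizontal line.
\begin{enumerate}
\item[(a)] $\sX_k\sC_kZ\approx0$, $\sA_k\sX_kZ\approx0$ and $\sA_{k+1}\sC_kZ\approx0$.
\item[(b)] There is a natural map $Z\to\sX_k\sX_kZ$ whose cone is an extension of two shifts of $\sC_k\sA_kZ$.
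\item[(c)] $\sM_k\sC_{k+1}\cong\sM_{k+1}\sC_k$ and $\sA_k\sM_{k+1}\cong\sA_{k+1}\sM_k$.
\item[(d)] $\sA_k\sX_{k+1}\sP_k\cong\sA_{k+1}$ and $\sA_k\sP_{k+1}^{\pm1}\sX_kZ\approx\sA_{k+1}Z$.
\item[(e)] $\sM_k\sM_{k+1}\sM_kZ\approx\sM_{k+1}\sM_k\sM_{k+1}Z$, provided that the three signs do not alternate, or that $\sA_kZ\approx0\approx\sA_{k+1}Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), a negative kink or a zigzag produces a factor $q^N$. For (b), change the second crossing to a positive one, which cancels the first. The cone of the crossing change is built from two shifts of $q^{1-N}\sC_k\sA_k\sX_k\cong t^{-1}q\,\sC_k\sA_k$. Part (c) is planar isotopy. Part (d) with $\sP$ consists of Legendrian Reidemeister moves. Replacing $\sP_{k+1}$ by its inverse only introduces shifts of $\sA_k\sX_kZ\approx0$.

For signs which do not alternate, (e) is a third Reidemeister move. Otherwise put
\[
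\Psi=\sX_k\sP_{k+1}^{-1}\sX_k,\qquad Z'=\sX_{k+1}\sP_k^{-1}\sX_{k+1}Z,\qquad
\Phi=\sX_k\sP_{k+1}\sX_k\cong\sX_{k+1}\sP_k\sX_{k+1}.
\]
By (d), $\sA_{k+1}\sP_k^{-1}\sX_{k+1}Z\approx\sA_kZ\approx0$. Two applications of (b) then give $\Phi Z'\approx Z$.

Next, $\sA_kZ'$ is built from $\sA_k\sX_{k+1}\sP_k\sX_{k+1}Z\cong\sA_{k+1}\sX_{k+1}Z$ and $\sA_k\sX_{k+1}\sX_{k+1}Z\approx\sA_kZ$. So it is negligible. Also $\sA_k\sP_{k+1}\sX_kZ'\approx\sA_{k+1}Z'\approx0$. Two more applications of (b) give $\Psi\Phi Z'\approx Z'$. Hence $\Psi Z\approx Z'$.
\end{proof}

\subsection{Standard objects}

Call $k$ a \textbf{descent} of $f$ if $k,k+1$ are paired or lie on interlaced chords. If $\{i,j\}$ is a chord with $i<j$, there is a descent in $[i,j-1]$: take the lower end of a shortest chord contained in $[i,j]$.

\begin{proposition}\label{prop:std}
There are objects $\Delta_f$, with $\Delta_\emptyset$ the empty tangle, which have the following properties.
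\begin{enumerate}
\item If $k,k+1$ are paired, then $\Delta_f\approx\sC_k\Delta_{f'}$, where $f'$ omits that chord. If they lie on interlaced chords, then $\Delta_f\approx\sM_k\Delta_{s_kf}$.
\item If $k,k+1$ have opposite signs and are not paired, then $\sA_k\Delta_f\approx0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on the number of chords and then on the number of interlaced pairs.

For (1) we must show that any two descents $j<k$ give equivalent objects. If $k\ge j+2$ and they do not involve the same two chords, the two operations commute and induction applies.

Suppose that $k=j+1$. Both descents are then of interlaced kind. If $j$ is paired with $j+2$, use Lemma~\ref{lem:rel}(c). Otherwise the three chords are pairwise interlaced, and we use Lemma~\ref{lem:rel}(e). Its hypothesis holds by (2) for the ruling with the three positions reversed.

The remaining case is that of chords $\{j,k\}$ and $\{j+1,k+1\}$ with $k\geq j+2$. Either $j+1$ is a descent, or the chord through $j+2$ lies inside $[j+2,k-1]$ and contains one. Comparing $j$ and $k$ with this third descent reduces to the previous cases.

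For (2), let $\alpha,\beta$ be the chords at $k,k+1$. If they are interlaced, use (1) and Lemma~\ref{lem:rel}(a). Otherwise we may assume by symmetry that $\beta=\{k+1,i\}$ with $i>k+1$, and we add an induction on $i-k$. Take a descent $j\in[k+1,i-1]$. If $j\ge k+2$, its operation commutes with $\sA_k$ and induction applies. If $i=k+2$, we have a zigzag.

We are left with the case where the chord $\gamma$ at $k+2$ is interlaced with $\beta$. Then $\gamma\ne\alpha$. Put $g=s_ks_{k+1}f$, which has $\gamma,\alpha,\beta$ at positions $k,k+1,k+2$. If $\gamma$ is not interlaced with $\alpha$, then
\[
\sA_k\Delta_f\approx\sA_k\sM_{k+1}\Delta_{s_{k+1}f}\cong\sA_{k+1}\sM_k\Delta_{s_{k+1}f}\approx\sA_{k+1}\Delta_g .
\]
Here $g$ has as many interlaced pairs as $f$, and $\beta$ has become shorter, so this is negligible.

If $\gamma$ is interlaced with $\alpha$, then $\sA_k\Delta_f\approx\sA_k\sM_{k+1}\sM_k\Delta_g$, and $\sA_{k+1}\Delta_g\approx0$ by induction. When $\gamma$ has the sign of $\beta$, we conclude by Lemma~\ref{lem:rel}(d). Otherwise $\sA_k\sX_{k+1}\sP_k^{-1}\Delta_g$ is built from
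\[
\sA_k\sX_{k+1}\sP_k\Delta_g\cong\sA_{k+1}\Delta_g\quad\text{and}\quad\sA_k\sX_{k+1}\Delta_g\approx\sA_k\Delta_{s_{k+1}g}.
\]
The latter is negligible too, since $s_{k+1}g$ has fewer interlaced pairs than $f$.
\end{proof}

Together with Lemma~\ref{lem:rel}(a),(b), this shows that $\sX_k\Delta_f\approx0$ if $k,k+1$ are paired, and $\sX_k\Delta_f\approx\Delta_{s_kf}$ otherwise. For equal signs, \eqref{eq:tri} gives triangles, up to $\approx$,
\begin{equation}\label{eq:B}
\begin{aligned}
\Delta_{s_kf}&\to\sB_k\Delta_f\to q^{-1}\Delta_f&&\text{if the two chords are interlaced,}\\
q\Delta_f&\to\sB_k\Delta_f\to\Delta_{s_kf}&&\text{if they are not.}
\end{aligned}
\end{equation}

Let $\ev_0=\sA_1^n$ be the plat closure. With $l_i$ as in Section~\ref{ss:cube}, put $\ev_i=\ev_{i-1}\sM_{l_i}$. Write $\sigma_k$ for the Legendrian crossing, which is $\sP_k$ or $\sX_k$.

\begin{lemma}\label{lem:ev}
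The object $\ev_i\Delta_f$ is negligible for $f\neq\tau_i$. For $f=\tau_i$ its homology in the stable range is $R\otimes\Lambda$, in homological degree $0$, with the $x_a$ acting as dots on the $n$ components. If $Z$ is built from standard objects, then there is an equivalence, natural in $Z$,
\[
\ev_0Z\approx\ev_\mu\sigma_{l_\mu}\cdots\sigma_{l_1}Z .
\]
\end{lemma}

\begin{proof}
For $i=0$ the first two claims follow from Proposition~\ref{prop:std} and the value of a circle. Let $k=l_i$. The chords of $\tau_{i-1}$ at $k,k+1$ are disjoint. In most cases $\sM_k\Delta_f$ is $\Delta_{s_kf}$ or negligible, and induction applies. The exception is an even crossing where the chords of $f$ are interlaced. There $\sP_k^{-1}\Delta_f$ differs from $\Delta_{s_kf}$ by shifts of $\Delta_f$, which $\ev_{i-1}$ kills. All these maps commute with dots at the right cusps.

For the last claim, $\ev_i\sigma_k$ is $\ev_{i-1}$ or $\ev_{i-1}\sX_k\sX_k$. By Lemma~\ref{lem:rel}(b) it suffices to see that $\ev_{i-1}\sC_k\sA_k\Delta_f\approx0$. If $f$ does not pair $k,k+1$, this is Proposition~\ref{prop:std}(2). If it does, we get a circle next to $\ev_{i-1}\Delta_f$, and $f\ne\tau_{i-1}$.
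\end{proof}

\section{The weight complex in Khovanov--Rozansky homology}\label{sec:compare}

We now match the two cubes. Section~\ref{ss:size} compares the sizes of their vertices, and Section~\ref{ss:gen} finds a generator which identifies the edges as well.

\subsection{Vertices}\label{ss:size}

For $I\subset\cE$, take the left cusps followed by the extended word. Replace the even crossings in $I$ by $q^{-1}1$ and the others by $\sB$, and close up with $\ev_\mu$. Call the resulting complex $\Gamma_I$. By Lemma~\ref{lem:ev}, $\langle L\rangle$ is equivalent to the total complex of the cube $(\Gamma_I)$. The equivalence respects the faces $I\supset S$.

We enlarge $\cD$ by variables for the segments in $\ev_\mu$, and extend $\chi_p$ by letting the colors pass straight through the crossings there. This does not affect Lemma~\ref{lem:gkm}. The ring $\cD$ acts on $\Gamma_I$ by dots.

\begin{lemma}\label{lem:size}
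In the stable range, the homology of $\Gamma_I$ is concentrated in degree $0$. It has a filtration by $\cD$-submodules with subquotients $q^{2\dim p-e}R\otimes\Lambda$, one for each $p\in Y_I^T$. On this subquotient $\cD$ acts through $\chi_p$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:B} from left to right. This filters $\Gamma_I$ by link diagrams, compatibly with dots. By Lemma~\ref{lem:ev}, the diagrams which are not negligible correspond to the sequences of rulings ending in $\tau$, hence to the fixed points. Their components are the curves of a single color. Their homology lies in degree $0$, so the long exact sequences break up.

It remains to find the shift. Among the thick edges, let $a_+$ raise $\ell$ and $a_-$ lower it. Let $b_-$ keep the ruling with the two chords interlaced, and let $b_+$ keep it with the chords not interlaced. Then
\[
a_++a_-+b_++b_-=e+\ell_0-|I|,\qquad a_--a_+=\ell_0,\qquad\dim p=a_++b_+ .
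\]
The shift is therefore $b_+-b_--|I|=2\dim p-e$.
\end{proof}

\subsection{A generator}\label{ss:gen}

Assume that $Y_\emptyset$ is nonempty. By Lemmas~\ref{lem:gkm} and~\ref{lem:size}, the part of $H^0(\Gamma_\emptyset)$ in $q$-degree $-e$ is a line. Let $\psi$ span it.

Let $W$ be the web obtained from $\Gamma_\emptyset$ by thickening all negative crossings. Then $H^0(\Gamma_\emptyset)$ is a quotient of the shifted state space of $W$. So $\psi$ lifts to a state of degree $-e-n(N-1)$, which we also call $\psi$. A fixed point $p$ gives a coloring $c(p)$ of $W$. This coloring is not shared by any web in which a negative crossing is smoothed. Hence the component $\psi_{c(p)}$ does not depend on the lift, and the same holds for every $\Gamma_I$.

\begin{lemma}\label{lem:full}
For large $N$ we have $\psi_{c(p)}\ne0$ for every $p\in Y_\emptyset^T$.
\end{lemma}

\begin{proof}
\emph{Some component is nonzero.} Define $\theta\in\cD$ as a product of differences of dots. Take one factor for each pair of left cusps. Take one more for each negative crossing, using two edges which its oriented smoothing joins.

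Suppose that $\theta$ does not vanish on a coloring. The colors then pass straight through the negative crossings, so each color traces closed curves which turn back only at cusps. The left cusps have distinct colors. Hence the coloring is some $c(p)$, up to a permutation of the colors.

If all $\psi_{c(p)}$ vanished, we would get $\theta\psi=0$ by $S_N$-symmetry. But $\chi_p(\theta)\ne0$ for all $p$, so $\theta$ acts injectively in the stable range by Lemma~\ref{lem:size}.

\emph{Congruences.} For a coloring $c$ and colors $a<b$, consider the edges, thin or thick, which carry exactly one of $a,b$. They form $\nu=\nu_{ab}(c)$ circles. The colorings congruent to $c$ modulo $\alpha=u_a-u_b$ are the $2^\nu$ colorings obtained by exchanging $a$ and $b$ on some of these circles.

Put $g_c=(\psi_c,\psi_c)$. It vanishes if and only if $\psi_c$ does. For $\phi\in\cD\otimes\C[u]$ the sum $\sum_c\phi(c)g_c=(\phi\psi,\psi)$ is a polynomial. Localize at a height one prime of $\C[u]$. By the Chinese remainder theorem, the sum over each congruence class is regular. So $g_c$ can only have poles along the $\alpha$.

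At $\alpha$, take for $\phi$ a product of factors $x-u_a$ or $x-u_b$, with one dot $x$ on each circle. This shows that $\alpha^\nu g_c$ is regular. Omitting one circle shows that $\alpha^{\nu-1}(g_c+g_{c'})$ is regular when $c'$ differs from $c$ on that circle only. Hence $\alpha^\nu g_c$ is a unit at $\alpha$ either for all colorings in a class or for none. Moreover
\[
\tilde g_c=g_c\prod_{a<b}(u_a-u_b)^{\nu_{ab}(c)}
\]
is a polynomial of degree $2\bigl(\deg\psi+\sum\nu_{ab}(c)\bigr)$.

\emph{Degrees.} Let $c=c(p)$. If $a\le n<b$, then $\nu_{ab}=1$, and if $a,b>n$, then $\nu_{ab}=0$. Let $a<b\le n$, and look only at the four strands colored $a$ or $b$. The circles start and end with the matching $\{1,2\},\{3,4\}$. They continue horizontally at an odd vertex where the two colors meet, and turn back at an even one. Let $v_{ab}$ be the number of these even vertices.

If the two chords have the same type, the even vertices occur at positions $1,2$ or $3,4$, so $\nu_{ab}=v_{ab}+2$. If they have opposite types, the even vertices occur at positions $2,3$, and there is one in $\ev_\mu$. Then $\nu_{ab}=v_{ab}$. In total $W$ has $e+2\ell_0$ even vertices. Therefore
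\[
\sum\nu_{ab}(c)=n(N-n)+e+2\ell_0+2\Bigl(\tbinom n2-\ell_0\Bigr)=e+n(N-1)=-\deg\psi .
\]

So each $\tilde g_{c(p)}$ is a constant. By the second step, if $\chi_p\equiv\chi_{p'}$ modulo some $x_a-x_b$, then $\tilde g_{c(p)}$ and $\tilde g_{c(p')}$ vanish together. The first step and the chains of Lemma~\ref{lem:gkm} finish the proof.
\end{proof}

\begin{theorem}\label{thm:compare}
In the stable range, the cube $(H^0(\Gamma_I))$ is isomorphic to $q^{-e}\cK\otimes\Lambda$. Consequently
\[
H^h\langle L\rangle\cong\bigoplus_iq^{2i-e}\,\gr_{2i}H^{2i+h}_{c,T}(Y(L))\otimes\Lambda .
\]
For any set $S$ of even crossings, the inclusion of the face $\langle L_S\rangle$ corresponds to $\gr\partial_S\otimes1$. The same holds for the non-equivariant complex, with $\Lambda$ replaced by $\C$.
\end{theorem}

\begin{proof}
If $Y_\emptyset$ is empty, everything vanishes. Otherwise let $\psi_I\in H^0(\Gamma_I)$ be the image of $\psi$ under the edge maps. By (F2) and Lemma~\ref{lem:full}, its component at $c(p)$ is nonzero for every $p\in Y_I^T$.

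The map $R\otimes\Lambda\to\C[u]$ sending $x_a$ to $u_a$ is injective in degrees at most $2(N-n)$. So in the stable range the annihilator of $\psi_I$ in $\cD\otimes\Lambda$ lies in the kernel of every $\chi_p\otimes1$. Thus $(\cD\otimes\Lambda)\psi_I$ surjects onto $q^{-e}H_T^*(Y_I)\otimes\Lambda$.

By Lemmas~\ref{lem:gkm} and~\ref{lem:size}, the latter has the same graded dimension as $H^0(\Gamma_I)$. Hence $\psi_I$ generates $H^0(\Gamma_I)$, and the surjection is an isomorphism. On both sides the edge maps are $\cD\otimes\Lambda$-linear and send generators to generators. So the cubes agree.

Each $\Gamma_I$ lives in homological degrees at most $0$ and, in the stable range, has homology only in degree $0$. The projection to $H^0(\Gamma_I)$ is therefore a quasi-isomorphism of total complexes there, compatible with faces. Now apply \eqref{eq:weight}. The homology is free over $\Lambda$ in the stable range, which gives the non-equivariant statement.
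\end{proof}

\section{Invariants of Lagrangian fillings}\label{sec:fill}

Section~\ref{ss:chart} describes charts and puts several fillings on one front. We compute their classes in Section~\ref{ss:class} and treat Whitehead doubles in Section~\ref{ss:wh}.

\subsection{Charts and faces}\label{ss:chart}

Let $\Sigma$ be an orientable decomposable filling of a knot $K$. A saddle is attached in a thin neighborhood of a Legendrian arc. By general position, the minima can therefore be moved to the bottom and the saddles attached simultaneously; see~\cite{EL}.

In the Lagrangian projection, a saddle resolves a crossing with a short Reeb chord. Rotate this projection locally by a right angle. In the front, the two strands then form a bigon $\sP\sP$, and the saddle smooths one of its crossings.

So $K$ has an \textbf{adapted front} containing disjoint bigons, such that smoothing the left crossing of each gives an unlink of maximal $\tb$. As a smooth surface, $\Sigma$ consists of the half-twisted bands at these crossings and of disks bounding the unlink. For a crossing $c$, let $\alpha_c$ be the Legendrian segment, parallel to the $y$-axis, which joins its two strands.

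We use compactly supported sheaves of $2$-periodic complexes on the front plane, and two facts about them.
\begin{enumerate}
\item[(S1)] A contact isotopy induces an equivalence between the categories of sheaves with singular support in a closed set and in its image. It preserves microlocal stalks, is defined over any ring, and commutes with base change \cite{GKS,STZ}.
\item[(S2)] For a plat front, a point $y\in Y$ gives a sheaf $\cF_y$ whose stalks are the $F^j_i$. This identifies the augmentation category with the category of sheaves of microlocal rank one along the link \cite{NRSSZ}.
\end{enumerate}
The construction in (S2) also applies to $y\in Y^S$. The singular support then lies in the union of the link and the $\alpha_c$ with $c\in S$. At $c$, the microlocal stalk along $\alpha_c$ is the cone of the map from the sum of the incoming and outgoing lines to the plane containing them. It is nonzero exactly when these lines coincide.

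Consider a sheaf of microlocal rank one along $K$, and a bigon of the adapted front. The cone of the map from the stalk below the bigon to the stalk above it is a plane. The regions to the left of, inside and to the right of the bigon give lines $\lambda_0,\lambda_1,\lambda_2$ in this plane. If the singular support is just $K$, then $\lambda_0\ne\lambda_1\ne\lambda_2$.

A sheaf for $K$ with $\lambda_0\neq\lambda_2$ at every bigon amounts to the unique object for the unlink, together with a choice of $\lambda_1\in\Gm$ at each bigon. These are the objects defined by the rank one local systems on $\Sigma$ \cite{STWZ,Li}. The condition $\lambda_0\ne\lambda_2$ is the sheaf form of the inversion of a Reeb chord in~\cite{EHK}.

For any plat front of $K$, the \textbf{chart} $U_\Sigma\subset Y$ is the open set of those $y$ for which $\cF_y$ is such an object. It is irreducible. Indeed, the objects are parametrized by a torus, their deformations lift to $Y$, and each isomorphism class in $Y$ is swept out by the units of a finite-dimensional algebra~\cite{NRSS}. Part (1) of Theorem~\ref{thm:intro} will not depend on irreducibility.

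\begin{lemma}\label{lem:common}
Let $\Sigma_1,\dots,\Sigma_k$ be orientable decomposable fillings of $K$. After a contact isotopy, $K$ has a plat front $L$ with sets $S_1,\dots,S_k$ of even crossings such that, for each pair $(\Sigma,S)=(\Sigma_i,S_i)$:
\begin{enumerate}
\item $L_S$ is an unlink of maximal $\tb$, and $\Sigma$ is smoothly the union of the bands at $S$ with disks bounding $L_S$;
\item $Y(L_S)$ has a $T$-invariant open neighborhood $\cN\subset Y^S$ with $\cN\cap Y\subset U_\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each filling gives a family of Legendrian arcs $\alpha_c$ with ends on $K$, one for the left crossing of each bigon in its adapted front. By small contact isotopies preserving $K$, we make the arcs of different fillings disjoint. The bigons of different fillings may still overlap.

Around each arc take a thin box, in the coordinates of its adapted front. The smoothing and the band at $c$ can be placed inside this box. The boxes are disjoint contact embeddings of star-shaped domains. So one contact isotopy takes them all to rescaled translates of their standard positions. After a generic perturbation, each arc is again the segment over an even crossing of the front. We reach plat position by pulling the cusps outwards along paths which avoid these crossings. This proves (1).

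For (2), the tautological flags over an affine open subset of $Y^S$ define a family of sheaves. Transport it by (S1) to the adapted front of $\Sigma$. The stalks are iterated cones of microlocal stalks, so they remain perfect. Hence the condition that $\lambda_0\oplus\lambda_2$ maps isomorphically to the plane at every bigon is open. It defines an invariant open set $\cN\subset Y^S$, with $\cN\cap Y=U_\Sigma$.

Let $y\in Y(L_S)$. The microlocal stalk of $\cF_y$ along each $\alpha_c$ with $c\in S$ is nonzero. In the adapted front this says that $\lambda_0=\lambda_1$ at each bigon. The right crossing of the bigon carries no extra singular support, so $\lambda_1\ne\lambda_2$. Thus $y\in\cN$.
\end{proof}

\subsection{The class of a filling}\label{ss:class}

Fix $L$ as in Lemma~\ref{lem:common}. The scalars in $T$ act trivially on all our varieties, so $H^*_{c,T}=H^*_{c,T'}\otimes\C[x]$. Since $Y\cong T'\times V$,
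\begin{equation}\label{eq:slice}
H^k_{c,T'}(Y)\cong H^{k-n+1}_c(V),
\end{equation}
with no change of weight. The same holds for invariant open subsets of $Y$.

For an irreducible component $C$ of $V$, let $\kappa_C\in H_c^{2\dim C}(V)$ be its \textbf{fundamental class}. By this we mean the extension by zero of the generator of top degree on the part of $C$ outside the other components. Restricting to the components and integrating shows that the $\kappa_C$ are linearly independent. They are pure of weight $2\dim C$.

\begin{theorem}\label{thm:class}
Let $\Sigma$ be one of the fillings, of genus $g$, and let $C$ be the closure of $U_\Sigma\cap V$. For large $N$, Theorem~\ref{thm:compare} and \eqref{eq:slice} identify $[\Sigma]_N$ with an element
\[
\xi\in\gr_{\delta-2g}H^\delta_c(V)
\]
such that $\omega^g\xi$ is a nonzero multiple of $\kappa_C$.
\end{theorem}

\begin{proof}
Let $c$ be the number of components of $L_S$. Then $\chi(\Sigma)=c-|S|=1-2g$ and $\tb(K)=2g-1$.

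We first work equivariantly. The class of the disks lies in the lowest $q$-degree of the homology of the unlink $L_S$. In $\langle L_S\rangle$ this degree is $c-n$, which does not depend on $N$. Under Theorem~\ref{thm:compare} the class therefore has the form $a\otimes1\otimes1$ in
\[
\gr H^*_{c,T'}(Y(L_S))\otimes\C[x]\otimes\Lambda .
\]
By (F3), the class of $\Sigma$ is its image under the inclusion of the face, up to a scalar. So it is $\xi\otimes1\otimes1$, where $\xi$ is a multiple of $\partial_Sa$. By (F3) again, $\xi\neq0$. The non-equivariant class is then $\xi\otimes1$.

In $\langle L\rangle$ the class has homological degree $w=2g-1+n$ and $q$-degree $1-2g-n$. So $\xi$ has weight $e+1-2g-n=\delta-2g$. Its degree in $H^*_c(V)$ is $\delta-2g+w-(n-1)=\delta$. By Proposition~\ref{prop:lef},
\[
0\ne\omega^g\xi\in\gr_{\delta+2g}H_c^{\delta+2g}(V).
\]

The unlink $L_S$ has ruling polynomial $z^{-c}$. Hence $Y(L_S)$ is a single stratum, with $n-c$ switches. It has $e-|S|$ even crossings, so
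\[
\dim Y(L_S)=\tfrac12(e-|S|+n-c).
\]
Take $\cN$ as in Lemma~\ref{lem:common}, and remove from it the irreducible components of $Y^S$ which do not meet $Y(L_S)$. Since $Y(L_S)$ is locally cut out by $|S|$ equations, we get
\[
\dim(\cN\cap V)\le\dim Y(L_S)+|S|-(n-1)=\tfrac12(\delta+2g).
\]

By \eqref{eq:support}, $\xi$ comes from $H^*_c(\cN\cap V)$, and hence so does $\omega^g\xi$. By the dimension bound, $\omega^g\xi$ is a linear combination of the $\kappa_{C'}$, where $C'$ runs over components of $V$ which meet $\cN\cap V\subset U_\Sigma$. As $U_\Sigma$ is irreducible, the only such component is $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro} and Corollary~\ref{cor:intro}]
All the fillings have the same genus $g$. By Proposition~\ref{prop:lef}, $\omega^g$ is injective on $\gr_{\delta-2g}H_c^*(V)$. An irreducible component cannot meet two disjoint open sets. So disjoint charts give nonzero combinations of disjoint sets of fundamental classes, which proves (1). Charts which meet have the same closure, which proves (2).

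Smoothly isotopic fillings have the same class, so their charts meet by (1). A point of the intersection provides the two local systems. On a disk there is only one local system.
\end{proof}

\begin{example}[Trefoil]
For the plat front with three even crossings we have $n=2$, $\delta=2$ and $g=1$. The variety $V$ is an irreducible surface with $q^2+1$ points over $\mathbb F_q$. Its cohomology consists of a class of weight $0$ in $H^2_c$ and the fundamental class. The five fillings of~\cite{EHK} have five different charts, but all their classes span the line $\gr_0H^2_c(V)$.
\end{example}

\begin{example}[The knot $m(9_{46})$]\label{ex:946}
The standard front of this knot has two normal rulings. It bounds two decomposable disks, whose augmentations belong to different rulings \cite{CNS,Ekh}. On the connected sum of $r$ copies, the $2^r$ boundary connected sums again belong to different rulings. So their augmentations are pairwise non-isomorphic, and their classes are linearly independent for large $N$.
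\end{example}

\subsection{Whitehead doubles}\label{ss:wh}

\begin{proof}[Proof of Theorem~\ref{thm:exotic}]
For a Legendrian knot $J$ with $\tb=-1$, let $J^{(2)}$ consist of $J$ and an oppositely oriented Reeb push-off, with one full twist $\sX\sX$ inserted. This is the $2$-cable with Seifert framing. The twist can be slid along $J$. For the standard unknot, $J^{(2)}$ is the two-component unlink of maximal $\tb$, by~\cite{EF}.

Let $D$ be a decomposable disk filling $K$. We double it as in~\cite{GSY}. Read from the top, each saddle replaces two adjacent antiparallel strands by a pair of cusps, and splits one component into two. In the double there are four strands at this place. Slide the twist onto the upper two. Between its two crossings the copies are nested, so we can perform the saddle on the inner copy and then on the outer one.

On the left this leaves $\sA_1\sA_2\sigma_3\cong\sA_1\sA_3\sigma_2\sigma_3\sigma_3$, which is a doubled cusp with one full twist. The same happens on the right. So each new component again carries one twist. Continuing in this way, we fill $K^{(2)}$ by $D$ and a parallel copy $D'$, and this filling is decomposable.

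Now insert the clasp $\sA_2\sP_3\sP_1\sC_2$ into $K^{(2)}$, obtaining a Legendrian Whitehead double $\mathrm{Wh}(K)$. A saddle between the two crossings of the clasp gives $\sA_2\sP_3\sC_2\,\sA_2\sP_1\sC_2$. This is the trivial tangle, by two first Reidemeister moves. Thus $\mathrm{Wh}(D)$, which consists of $D$, $D'$ and this band, is a decomposable disk filling $\mathrm{Wh}(K)$.

Suppose that $\mathrm{Wh}(D_i)$ and $\mathrm{Wh}(D_j)$ define isomorphic sheaves. The last saddle is common to both. Undoing it gives an isomorphism $\cF_{D_i}\oplus\cF_{D_i'}\cong\cF_{D_j}\oplus\cF_{D_j'}$ of sheaves for $K^{(2)}$. The two summands on each side are indecomposable and have singular support on different components. So $\cF_{D_i}\cong\cF_{D_j}$, and $i=j$. By Corollary~\ref{cor:intro}, no two of the doubled disks are smoothly isotopic.

The complement of the Whitehead double of a slice disk has fundamental group $\Z$~\cite{GHKP}. Two slice disks with this property and the same boundary are topologically isotopic relative to the boundary~\cite{CP}. Example~\ref{ex:946} supplies suitable $D_1,\dots,D_k$ for every $k$.
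\end{proof}

\end{document}
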